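# The exact convergence exponent of fictitious play

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 1958, the best general bound on the duality gap of fictitious play in an $m\times n$ zero-sum game has been $O(t^{-1/(m+n-2)})$. We prove the bound $O(t^{-1/\min(m,n)})$ for every game and every way of breaking ties. It matches the lower bound of Daskalakis and Pan, and so determines the worst-case exponent for all $m,n\ge 2$. We also prove a polynomial rate for generalized fictitious play (Frank–Wolfe) with a Lipschitz monotone operator on an arbitrary compact convex set. The proof for general convex sets uses the entropy-smoothed Lyapunov function of Faizal, Ozdaglar and Wainwright. We evaluate it along the unsmoothed dynamics and vary its temperature.

## 1. Introduction

### 1.1 Matrix games

Let $A\in\mathbb R^{m\times n}$. Fictitious play [Br] starts from the count vectors $x_0=0$ and $y_0=0$. In round $t$ the players choose
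$$i_t\in\arg\max_i (Ay_t)_i,\qquad j_t\in\arg\min_j (A^\top x_t)_j,$$
and set $x_{t+1}=x_t+e_{i_t}$ and $y_{t+1}=y_t+e_{j_t}$. Ties are broken arbitrarily. In the *alternating* version, the column player responds to $x_{t+1}$ instead of $x_t$. The duality gap of the empirical strategies is
$$\mathrm{Gap}_t=\frac1t\Big(\max_i(Ay_t)_i-\min_j(A^\top x_t)_j\Big).$$

**Previous upper bounds.** Robinson [Ro] proved that $\mathrm{Gap}_t\to0$. Shapiro [Sh] derived the rate $O(t^{-1/(m+n-2)})$ from her proof. This is still the general bound quoted in recent work [ALW26, Hk], and to my knowledge it has not been improved. The rate $O(t^{-1/2})$ is known for positive diagonal matrices with fixed tie-breaking [ALW21]. It is also known for generalized rock-paper-scissors under symmetric play [LPSW].

**Previous lower bounds.** Karlin [Kar] conjectured the rate $O(t^{-1/2})$ for all games. Daskalakis and Pan refuted this.

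> **Theorem ([DP, Theorem 2]).** For every $k\ge2$, some run of simultaneous fictitious play on the identity matrix $I_k$ has $\mathrm{Gap}_t=\Theta(t^{-1/k})$ along an infinite sequence of times.

With no ties after the first round, Wang [Wa] obtained $\Omega(t^{-1/3})$. Abernethy, Lazarsfeld and Wibisono [ALW26] extended this to $\Theta(t^{-1/k})$, using $O(k^2)$ actions.

Thus the worst-case exponent was known only to lie between $1/(m+n-2)$ and $1/\min(m,n)$. As in [DP] and [ALW26], the constant in a rate may depend on the game.

**New result.** Let $r(A)$ be the least $r$ for which one can write
$$a_{ij}=\langle u_i,v_j\rangle+b_i+c_j\qquad\text{with } u_i,v_j\in\mathbb R^r. \tag{1}$$
Clearly $r(A)\le\operatorname{rank}A$. Subtracting the first row from every row, or the first column from every column, shows that $r(A)\le\min(m,n)-1$.

**Theorem 1.** *For every matrix $A$ there is a constant $C_A$ such that every run of simultaneous or alternating fictitious play satisfies*
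$$\mathrm{Gap}_t\le C_A\,t^{-1/(r(A)+1)}\le C_A\,t^{-1/\min(m,n)}\qquad(t\ge1).$$

This is sharp. For $2\le k\le\min(m,n)$, duplicate rows and columns of $I_k$ to obtain an $m\times n$ matrix with $r(A)=k-1$. The Daskalakis–Pan run is still a valid run. Hence **the worst-case exponent of fictitious play in $m\times n$ games is exactly $1/\min(m,n)$.** Among games with $r(A)=r\ge1$, it is exactly $1/(r+1)$.

For example, the bound for $n\times n$ games improves from $O(\varepsilon^{-(2n-2)})$ rounds to $O(\varepsilon^{-n})$ rounds. Karlin's rate holds in every $2\times n$ game, where Shapiro's bound gives only $O(t^{-1/n})$. Section 4 gives the corresponding result for zero-sum polymatrix games.

### 1.2 Arbitrary convex sets

Let $K$ be a compact convex subset of a Euclidean space, of dimension $d\ge1$. Let $F$ be Lipschitz on $K$ and monotone, meaning $\langle F(x)-F(y),x-y\rangle\ge0$. Hammond's generalized fictitious play [Ham] is the Frank–Wolfe iteration
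$$x_1\in K,\qquad p_t\in\arg\min_{p\in K}\langle F(x_t),p\rangle,\qquad x_{t+1}=x_t+\frac{p_t-x_t}{t+1}. \tag{2}$$
Its error is $\operatorname{gap}(x)=\max_{p\in K}\langle F(x),x-p\rangle$.

Hough [Ho] proved that $\operatorname{gap}(x_t)\to0$ when $F$ is $C^1$. He obtained rates on strongly convex sets and left the rate on general sets as an open problem. Harks [Hk] obtained $O(1/t)$ on polytopes, under a coercivity condition on the Jacobian at the solution. Chen and Mazumdar [CM] obtained rates for a modified method with a smoothed oracle. The next theorem needs no curvature, coercivity or modification of the method.

Put $\Lambda=\operatorname{diam}(K)\,\big(\sup_K\|F\|+\operatorname{Lip}(F)\operatorname{diam}(K)\big)$.

**Theorem 2.** *Every run of (2) satisfies the following for all $T\ge1$.*

*(a) $\operatorname{gap}(x_T)\le C d^2\Lambda\,T^{-1/(12d)}$, where $C$ is an absolute constant.*

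*(b) If $K$ is a polytope, then $\operatorname{gap}(x_T)\le C_K\Lambda\,T^{-1/(d+1)}$, where $C_K$ depends only on $K$.*

The Daskalakis–Pan run is an instance of (2) with $d=2k-2$. So the optimal exponent in both parts is $\Theta(1/d)$.

### 1.3 Method

Faizal, Ozdaglar and Wainwright [FOW] study *smoothed* best-response dynamics. They regularize Harris's Lyapunov function [Har] by entropy:
$$V_\tau=\max_\pi\{\text{payoff of }\pi+\tau\cdot\text{entropy of }\pi\}.$$
The maximizer is the logit response. The Hessian of $V_\tau$ is $1/\tau$ times a covariance matrix under that response. They also use a drift inequality that holds only in a good region, and they bound the speed of the iterates to count how long it remains valid.

Their drift inequality requires logit play, so it does not apply to fictitious play. In Theorem 2(a) we instead use $V_\tau$ to measure the unsmoothed trajectory at many temperatures.

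For Theorem 1 we track the least tolerance $\sigma_t$ at which the near-best responses affinely span the game. It can also be read as the temperature below which the Hessian degenerates. Because the speed is bounded, play stays in a lower-dimensional subgame for about $\sigma_t$ rounds. This permits an induction over subgames, in the spirit of Robinson.

The improvement comes from parity. In even dimension, a small $\sigma_t$ confines the *Lyapunov value* to a few short intervals, which gives Robinson's inductive step. In odd dimension, a small $\sigma_t$ confines the *time* to a few short intervals, and the exponent does not deteriorate. (Parity arguments for symmetric games go back to Kaplansky [Kap].)

For Theorem 2 we compare the partition function of $V_\tau$ at a sequence of temperatures. We then group together times whose logit responses overlap.

## 2. A covering lemma

Let $E_{t_0},\dots,E_T$ be real numbers. The *cost* of a set $X\subseteq\{t_0,\dots,T-1\}$ is the least $c\ge0$ such that
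$$E_{b+1}-E_a\le c\qquad\text{for all } a\le b\text{ in }X.$$
The set $X$ need not be an interval.

**Lemma 1.** *If finitely many such sets cover $\{t_0,\dots,T-1\}$, then $E_T-E_{t_0}$ is at most the sum of their costs.*

*Proof.* Start at $a=t_0$. While $a<T$, choose a set containing $a$, let $b$ be its largest element, and move to $b+1$. This move raises $E$ by at most the cost of that set. The set now lies entirely in the past, so it is never chosen again. ∎

## 3. The skew-symmetric score process

Let $S$ be a finite set, let $M\in\mathbb R^{S\times S}$ satisfy $M^\top=-M$, and let $\kappa\ge0$. For a score vector $z_t\in\mathbb R^S$, define the *energy* and the *lags* by
$$E_t=\max_i z_t(i),\qquad L_t(i)=E_t-z_t(i)\ge0 .$$
A *$\kappa$-run* of length $T$ is a sequence $z_0,\dots,z_T$ with
$$z_{t+1}=z_t+Me_{i_t},\qquad L_t(i_t)\le\kappa\qquad(0\le t<T).$$
The initial vector $z_0$ is arbitrary. This freedom is needed for the induction.

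Let $\mathcal A$ be the affine hull of the rows of $M$, and let $d=d(M)=\dim\mathcal A$. Put
$$\alpha_d=\frac{\lfloor d/2\rfloor}{\lfloor d/2\rfloor+1}.$$

**Theorem 3.** *There is a constant $C(M,\kappa)$, independent of $z_0$, such that every $\kappa$-run of length $T\ge1$ satisfies*
$$E_T-E_0\le C(M,\kappa)\,T^{\alpha_d}.$$

Rescale so that $|M_{ij}|\le1/2$. Each score then changes by at most $1/2$ per round, so
$$|E_t-E_s|\le|t-s|,\qquad |L_t(i)-L_s(i)|\le|t-s|. \tag{3}$$

We argue by induction on $d$. If $d=0$, all rows are equal, so $M_{ij}=M_{jj}=0$ and the energy is constant. From now on let $d\ge1$, and assume the theorem for all smaller dimensions.

### 3.1 The critical temperature

Call $I\subseteq S$ *spanning* if the rows indexed by $I$ have affine hull $\mathcal A$. Define
$$\sigma_t=\min_{I\text{ spanning}}\ \max_{i\in I}L_t(i),$$
and let $I(t)$ be a minimizer. By definition, the set $\{i:L_t(i)<\sigma_t\}$ is not spanning.

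*Relation to the smoothed Lyapunov function.* As a function of the count vector $x$, the function of [FOW] is
$$V_\tau(x)=\tau\log\sum_i e^{(z_0+Mx)_i/\tau}.$$
At time $t$, the matrix $\tau\nabla^2V_\tau$ is the covariance of the rows of $M$ under the logit response $\pi(i)\propto e^{-L_t(i)/\tau}$. Its $d$-th largest eigenvalue is $\Theta_M(e^{-\sigma_t/\tau})$. For the lower bound, each row in $I(t)$ has probability at least $e^{-\sigma_t/\tau}/|S|$. For the upper bound, the rows with lag below $\sigma_t$ lie in a hyperplane of $\mathcal A$, and each other row has probability at most $e^{-\sigma_t/\tau}$. So $\sigma_t$ is the temperature below which the Hessian degenerates. The proof uses only the definition of $\sigma_t$.

**Lemma 2 (large critical temperature).** *There is $C_1=C_1(M,\kappa)$ with the following property. If $\ell\ge1$ and $\sigma_a>\kappa+\ell$, then*
$$E_b-E_a\le C_1\ell^{\alpha_{d-1}}\qquad\text{for } a\le b\le\min(a+\ell,T).$$
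*If $d=1$, one may take $C_1=0$.*

*Proof.* Let $S'=\{i:L_a(i)<\sigma_a\}$, and let $M'$ be the principal submatrix of $M$ on $S'$. The set $S'$ is nonempty and not spanning. The rows of $M'$ are coordinate projections of the rows of $M$ indexed by $S'$. Hence $d(M')\le d-1$.

If $a\le s\le b$ and $L_s(i)\le\kappa$, then (3) gives $L_a(i)\le\kappa+\ell<\sigma_a$. Thus $S'$ contains every action played, and every maximizer, during this interval. The restriction of $z_a,\dots,z_b$ to $S'$ is therefore a $\kappa$-run for $M'$ with the same energies.

Apply the induction hypothesis, noting that $\alpha_d$ is nondecreasing in $d$. Take the largest constant over the finitely many possible sets $S'$. If $d=1$, then $M'=0$ and the energy is constant. ∎

**Lemma 3 (small critical temperature).** *There is $\Gamma=\Gamma(M)$ with the following property. For each run there are real numbers $c_I$, one for each spanning set $I$, such that for all $t$:*

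- *if $d$ is even, then $|E_t-c_{I(t)}|\le\Gamma\sigma_t$;*
- *if $d$ is odd, then $|t-c_{I(t)}|\le\Gamma\sigma_t$.*

*Proof.* The row space of $M$ has dimension $d$ if $0\in\mathcal A$, and dimension $d+1$ otherwise. A real skew-symmetric matrix has even rank. Hence $0\in\mathcal A$ exactly when $d$ is even.

*Suppose $d$ is even.* For each spanning $I$, write $0$ as an affine combination of the rows in $I$. This gives a vector $w^I$ supported on $I$ with
$$\mathbf 1^\top w^I=1,\qquad (w^I)^\top M=0 .$$
Then $\langle w^I,z_t\rangle$ is constant in $t$, so
$$\sum_i w^I_iL_t(i)=E_t-\langle w^I,z_0\rangle. \tag{4}$$

*Suppose $d$ is odd.* Every $x$ with $x^\top M=0$ satisfies $\mathbf 1^\top x=0$, since otherwise rescaling $x$ would show $0\in\mathcal A$. Thus $\mathbf 1$ is orthogonal to $\ker M^\top=\ker M$. It follows that $\mathbf 1^\top=y^\top M$ for some $y$.

Skew-symmetry gives $\mathbf 1^\top y=y^\top My=0$. So $\mathbf 1^\top$ is a combination of rows whose coefficients sum to zero. In other words, it lies in the direction space of $\mathcal A$. For each spanning $I$ there is therefore a vector $w^I$ supported on $I$ with
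$$\mathbf 1^\top w^I=0,\qquad (w^I)^\top M=\mathbf 1^\top .$$
Now $\langle w^I,z_t\rangle$ rises by exactly $1$ in each round, whichever action is played. Hence
$$\sum_i w^I_iL_t(i)=-t-\langle w^I,z_0\rangle. \tag{5}$$

In both cases the vectors $w^I$ depend only on $M$. Put $\Gamma=\max_I\|w^I\|_1$. For $I=I(t)$, the left side of (4) or (5) has absolute value at most $\Gamma\sigma_t$. Take $c_I=\langle w^I,z_0\rangle$ in the even case and $c_I=-\langle w^I,z_0\rangle$ in the odd case. ∎

Let $N$ be the number of spanning sets. In each parity we now cover $\{0,\dots,T-1\}$ and apply Lemma 1.

### 3.2 The inductive step for even $d=2r$

Here $\alpha_{d-1}=1-1/r$. Put $\ell=\lceil T^{r/(r+1)}\rceil\le T$.

Group the times with $\sigma_t\le\kappa+\ell$ according to $I(t)$. There are at most $N$ groups. By Lemma 3 and (3), each has cost at most $2\Gamma(\kappa+\ell)+1$.

Group the remaining times according to the block $[k\ell,(k+1)\ell)$ that contains them. There are at most $2T/\ell$ groups. By Lemma 2, each has cost at most $C_1\ell^{1-1/r}$.

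Lemma 1 gives
$$E_T-E_0\le N\big(2\Gamma(\kappa+\ell)+1\big)+2C_1T\ell^{-1/r}=O\big(T^{r/(r+1)}\big).$$

### 3.3 The inductive step for odd $d$

Here $\alpha:=\alpha_d=\alpha_{d-1}$. Put $N_1=N(2\Gamma(\kappa+2)+2)$. We use three kinds of sets.

1. *Times with $\sigma_t\le\kappa+1$.* By Lemma 3, each lies within $\Gamma(\kappa+1)$ of some $c_I$. So there are at most $N_1$ of them. Use singletons, each of cost at most $1$.

2. *Times with $\kappa+2^j<\sigma_t\le\kappa+2^{j+1}$, for each integer $j\ge0$ with $2^j<T$.* By Lemma 3, each lies within $\Gamma(\kappa+2)2^j$ of some $c_I$. So, for a given $j$, these times meet at most $N_1$ of the blocks $[k2^j,(k+1)2^j)$. Group them by block. By Lemma 2 with $\ell=2^j$, each group has cost at most $C_12^{j\alpha}$.

3. *Times with $\sigma_t>\kappa+T$.* By Lemma 2 with $\ell=T$, these form a single set of cost at most $C_1T^\alpha$.

These sets cover all times, so Lemma 1 gives
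$$E_T-E_0\le N_1+N_1C_1\sum_{j\ge0:\ 2^j<T}2^{j\alpha}+C_1T^\alpha .$$
If $d=1$, then $C_1=0$ and the right side is a constant. If $d\ge3$, then $\alpha\ge1/2$ and the geometric sum is $O(T^\alpha)$.

The initial vector affects only the locations $c_I$, and none of the bounds depends on those locations. This proves Theorem 3. ∎

## 4. Proof of Theorem 1, and polymatrix games

Take $S=[m]\times[n]$, $z_0=0$, and the skew-symmetric matrix
$$M_{(i,j),(k,l)}=a_{il}-a_{kj}.$$
If the pair $(i_t,j_t)$ is played in round $t$, then
$$z_t(i,j)=(Ay_t)_i-(A^\top x_t)_j,\qquad E_t=t\,\mathrm{Gap}_t .$$
Simultaneous fictitious play is a $0$-run. Alternating fictitious play is a $\kappa$-run with $\kappa=2\max|a_{ij}|$, because one row play changes each column score by at most $\max|a_{ij}|$.

Use the representation (1) with $r=r(A)$. It gives
$$M_{(i,j),(k,l)}=\langle u_i,v_l\rangle-\langle u_k,v_j\rangle+(b_i-c_j)+(c_l-b_k).$$
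So row $(i,j)$ of $M$ is the image of $(u_i,v_j,b_i-c_j)\in\mathbb R^{2r+1}$ under one fixed affine map. Hence $d(M)\le2r+1$. Theorem 3 gives $E_t\le C_At^{r/(r+1)}$, and dividing by $t$ proves Theorem 1. ∎

Now consider a zero-sum polymatrix game, the setting of [FOW]. It is given by a block payoff matrix $R$ with zero diagonal blocks, such that $\pi^\top R\pi=0$ for every mixed profile $\pi$. Its Nash gap is $\max_{\pi'}\pi'^\top R\pi$. Ewerhart and Valkanova [EV] proved that fictitious play converges in these games.

**Corollary.** *Suppose player $i$ has $n_i$ actions, and put $D=\sum_i(n_i-1)$. Under simultaneous fictitious play with any tie-breaking, the empirical profile has Nash gap $O_R\big(t^{-1/(\lfloor D/2\rfloor+1)}\big)$.*

*Proof.* Let $S$ be the set of pure profiles, viewed as vertices of the product of simplices. Put $M_{st}=s^\top Rt$ for $s,t\in S$. Applying the zero-sum identity to two profiles and their midpoint shows that $M$ is skew-symmetric. Row $s$ depends linearly on $s$, so $d(M)\le D$. Fictitious play is a $0$-run from $z_0=0$, and its energy is the number of rounds times the Nash gap. Apply Theorem 3. ∎

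## 5. Proof of Theorem 2

Identify the affine hull of $K$ with $\mathbb R^d$, and project $F$ onto its direction space. This changes neither the run nor the gap, and does not increase $\Lambda$. The case $\Lambda=0$ is trivial, so rescale $F$ to make $\Lambda=1$. Then $\operatorname{gap}\le1$ on $K$.

### 5.1 Lags and a window inequality

Put $B=K-K$ and $u_t=tF(x_t)$. Define
$$L_t(p)=\langle u_t,p-p_t\rangle,\qquad E_t=L_t(x_t)=t\operatorname{gap}(x_t).$$
The lag $L_t$ is affine on $\mathbb R^d$, nonnegative on $K$, and zero at $p_t$.

From (2), $\|u_{t+1}-u_t\|\le\sup\|F\|+\operatorname{Lip}(F)\operatorname{diam}K$. Optimality of $p_s$ gives $L_t(p)-L_s(p)\le\langle u_t-u_s,p-p_t\rangle$, and the same holds with $s$ and $t$ exchanged. Therefore
$$|\langle u_t-u_s,v\rangle|\le|t-s|\quad(v\in B),\qquad |L_t(p)-L_s(p)|\le|t-s|\quad(p\in K). \tag{6}$$

**Lemma 4.** *Let $1\le a<b$, and let $\bar p$ be the average of $p_a,\dots,p_{b-1}$. Then*
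$$E_b-E_a\le L_b(\bar p)-L_a(\bar p).$$
*In particular, $E_{t+1}-E_t\le1$.*

*Proof.* By (2), $bx_b=ax_a+(b-a)\bar p$. So $w:=b(x_b-\bar p)$ also equals $a(x_a-\bar p)$. Hence $E_t-L_t(\bar p)=\langle F(x_t),w\rangle$ for $t\in\{a,b\}$.

Since $x_a-x_b=(1/a-1/b)w$ is a positive multiple of $w$, monotonicity gives $\langle F(x_b),w\rangle\le\langle F(x_a),w\rangle$. This is the claimed inequality. The last statement follows from (6). ∎

### 5.2 Smoothing

Fix an integer $q\ge2$. Put $\delta=1/(q^6-1)$ and $K_\delta=K+\delta B$. For $p\in K_\delta$ define
$$\widetilde L_t(p)=\min\{L_t(p'):p'\in K,\ p-p'\in\delta B\}.$$
This function is convex and nonnegative, and it vanishes on $p_t+\delta B$. On $K_\delta$ we have
$$|\widetilde L_t-\widetilde L_s|\le|t-s|,\qquad |L_t-L_s|\le\widetilde L_t+\widetilde L_s+\delta|t-s|. \tag{7}$$
The first inequality follows from (6). For the second, let $p'$ attain $\widetilde L_t(p)$. Then
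$$(L_t-L_s)(p)\le(L_t-L_s)(p')+\delta|t-s|\le\widetilde L_t(p)+\delta|t-s|,$$
and the same argument applies with $s$ and $t$ exchanged.

Normalize Lebesgue measure so that $B$ has volume $1$, and define
$$Z_t(\tau)=\int_{K_\delta}e^{-\widetilde L_t(p)/\tau}\,dp .$$
Then $E_t+\tau\log Z_t(\tau)$ is the entropy-smoothed Harris function on the thickened set $K_\delta$. Its logit response has density $e^{-\widetilde L_t/\tau}/Z_t(\tau)$.

The integrand equals $1$ on $p_t+\delta B$, and $K_\delta\subseteq p_t+(1+\delta)B$. Hence
$$\delta^d\le Z_t(\tau)\le(1+\delta)^d=q^{6d}\delta^d .$$
Use the integer temperatures $\tau_j=\delta^{-j}$ for $0\le j\le6d$. By the last display, each time $t$ has some $j\in\{1,\dots,6d\}$ with
$$Z_t(\tau_j)\le q\,Z_t(\tau_{j-1}). \tag{8}$$
Call the least such $j$ the *level* of $t$.

### 5.3 Grouping times by their logit responses

We need a standard kind of anti-concentration bound for log-concave measures.

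**Lemma 5.** *Let $U\ge0$ be convex on a convex body in $\mathbb R^d$, and let $\nu$ be the probability measure on that body with density proportional to $e^{-U}$. If $U(\bar p)\le1$, then every affine function $g$ and every $s>0$ satisfy*
$$|g(\bar p)|\int e^{-|g|/s}\,d\nu\le2(d+2)s .$$

*Proof.* Assume $g(\bar p)\ne0$. For $\lambda\in[0,1)$, the map $h(p)=(1-\lambda)p+\lambda\bar p$ sends the body into itself and has Jacobian $(1-\lambda)^d$. It satisfies
$$U(h(p))\le U(p)+\lambda,\qquad |g(h(p))-\lambda g(\bar p)|\le|g(p)| .$$
Restrict the left integral below to the image of $h$, change variables, and use $e^{-\lambda}\ge1-\lambda$. This gives
$$\int e^{-|g-\lambda g(\bar p)|/s}\,d\nu\ \ge\ (1-\lambda)^{d+1}\int e^{-|g|/s}\,d\nu .$$
Now integrate over $\lambda\in[0,1)$. By Fubini's theorem, the left side integrates to at most $2s/|g(\bar p)|$. The factor $(1-\lambda)^{d+1}$ integrates to $1/(d+2)$. ∎

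**Lemma 6.** *Let $I$ be a block of at most $\tau_j$ consecutive times. The times of level $j$ in $I$ can be covered by at most $6q$ sets, each of cost at most $200(d+2)q^2\tau_{j-1}$.*

*Proof.* Write $\theta=\tau_j$ and $\tau=\tau_{j-1}=\delta\theta$.

*A common reference measure.* Let $U=\theta^{-1}\max_{t\in I}\widetilde L_t$, a nonnegative convex function on $K_\delta$. By (7),
$$\widetilde L_t/\theta\le U\le\widetilde L_t/\theta+1\qquad(t\in I).$$
In particular $U(p_t)\le1$ for $t\in I$, so $U\le1$ on $P=\operatorname{conv}\{p_t:t\in I\}$. Put $Z=\int_{K_\delta}e^{-U}$ and $d\nu=e^{-U}dp/Z$. Note that $Z\le Z_t(\theta)$ for every $t\in I$.

For $t\in I$ of level $j$, let $f_t$ be the density with respect to $\nu$ of the logit response at temperature $\tau$. By (8) and $\theta\ge2\tau$,
$$f_t=\frac{Z}{Z_t(\tau)}\,e^{U-\widetilde L_t/\tau}\le e\,q\,e^{-\widetilde L_t/(2\tau)}. \tag{9}$$
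Thus $\int f_t\,d\nu=1$ and $1\le\int f_t^2\,d\nu\le eq$.

*There are few centers.* Choose a maximal family of level-$j$ times in $I$, called centers, such that $\int f_cf_{c'}\,d\nu<1/2$ for distinct centers $c,c'$. If there are $k$ centers, then
$$k^2\le\int\Big(\sum_cf_c\Big)^2d\nu\le k\,eq+k^2/2 .$$
So $k\le2eq<6q$. By maximality, each level-$j$ time $a\in I$ can be assigned to a center $c$ with $\int f_af_c\,d\nu\ge1/2$. A center is assigned to itself.

*Overlap forces the lags to be close.* Let $a$ be assigned to $c$, and put $g=L_a-L_c$. Since $\delta|a-c|\le\tau$, (7) gives $\widetilde L_a+\widetilde L_c\ge|g|-\tau$. Together with (9), this yields
$$\tfrac12\le e^{5/2}q^2\int e^{-|g|/(2\tau)}\,d\nu .$$
Lemma 5 with $s=2\tau$ now shows that, for every $\bar p\in P$,
$$|L_a(\bar p)-L_c(\bar p)|\le8e^{5/2}(d+2)q^2\tau\le98(d+2)q^2\tau .$$

Suppose $a<b$ have the same center. The average of $p_a,\dots,p_{b-1}$ lies in $P$. So Lemma 4 and the triangle inequality give $E_b-E_a\le196(d+2)q^2\tau$. Adding $E_{b+1}-E_b\le1$ shows that the times assigned to one center form a set of the claimed cost. ∎

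### 5.4 Conclusion

*Proof of (a).* Let $q=\lfloor T^{1/(36d)}\rfloor$. If $q<2$, then $T^{1/(12d)}<8$ and the claim follows from $\operatorname{gap}\le1$.

Otherwise $\tau_j\le q^{36d}\le T$ for all $j\le6d$. For each level $j$, split $\{1,\dots,T-1\}$ into at most $2T/\tau_j$ blocks of length at most $\tau_j$. Lemmas 1 and 6, with $E_1\le1$, give
$$E_T\le1+\sum_{j=1}^{6d}\frac{2T}{\tau_j}\cdot6q\cdot200(d+2)q^2\tau_{j-1}=1+14400\,d(d+2)\,q^3\delta\,T .$$
Finally, $q^3\delta\le2q^{-3}\le16\,T^{-1/(12d)}$. Dividing by $T$ proves (a). ∎

*Proof of (b).* On a polytope, affine dimension can replace the partition function. Let $q=\lfloor T^{1/(d+1)}\rfloor$ and $\tau_j=q^j\le T$ for $0\le j\le d+1$. Let $S_j(t)$ be the set of vertices $v$ with $L_t(v)\le\tau_j$.

These $d+2$ sets are nonempty and nested. So for some $j\in\{1,\dots,d+1\}$, the sets $S_{j-1}(t)$ and $S_j(t)$ have the same affine hull. Group the times $t<T$ by three data:

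- the least such $j$;
- the block of length $\tau_j$ that contains $t$;
- the set $S=S_{j-1}(t)$.

For each $j$ there are $O_K(T/\tau_j)$ groups.

Let $a<b$ lie in one group. Each $p_s$ with $a\le s<b$ is a convex combination of vertices on which $L_s$ vanishes. By (6), these vertices belong to $S_j(a)$. So the average $\bar p$ in Lemma 4 lies in $K\cap\operatorname{aff}S$.

The affine function $L_b-L_a$ has absolute value at most $\tau_{j-1}$ on $S$. Since $K$ is compact and there are finitely many possible sets $S$, this function is $O_K(\tau_{j-1})$ on $K\cap\operatorname{aff}S$. By Lemma 4, the group has cost $O_K(\tau_{j-1})$. Lemma 1 now gives $E_T=O_K(T/q)$, which proves (b). ∎

## 6. What remains open

1. The constant $C_A$ in Theorem 1 depends on the conditioning of $A$, through $\Gamma$. I do not prove that it can be bounded in terms of $m$, $n$ and $\max|a_{ij}|$ alone, as Shapiro's constant can.
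2. The upper bounds hold for every tie-breaking rule, but the matching lower bound of [DP] uses adversarial ties. The exact exponent under a fixed rule, asked for in [ALW26], remains open in general.
3. Theorem 2 determines the exponent on convex sets only up to an absolute constant factor.
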